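\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}
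\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A sharp uniqueness criterion]{A sharp uniqueness criterion for bounded distributional solutions of nonlocal equations of porous medium type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35A02, 35B50, 35D30, 35K65, 35R09, 35R11, 60G51}
\keywords{uniqueness, distributional solutions, porous medium equation, fast diffusion, L\'evy operators, sector condition, duality estimates, convex integration}

\begin{abstract}
We decide when bounded distributional solutions of $\partial_tu-\mathcal L[\varphi(u)]=0$ are determined by their initial data. Here $\mathcal L$ generates an arbitrary L\'evy process, symmetric or not, and $\varphi$ is an arbitrary continuous nondecreasing function. If the symbol $\Psi$ of $-\mathcal L$ satisfies the sector condition $|\operatorname{Im}\Psi|\le K(1+\operatorname{Re}\Psi)$, then every bounded initial datum has exactly one bounded solution, with no integrability or regularity assumption. This covers all symmetric operators. If the sector condition fails and $\varphi$ is not affine, then every bounded initial datum has uncountably many bounded solutions. The first result rests on a new $L^p$-estimate for a linear equation with a measurable coefficient, and the second on convex integration.
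\end{abstract}

\maketitle

\section{Introduction}

This paper gives a necessary and sufficient condition for uniqueness of bounded distributional solutions of the Cauchy problem
\begin{align}
\partial_tu-\Lv[\varphi(u)]&=0 &&\text{in}\quad Q_T:=\R^N\times(0,T),\label{E}\\
u(x,0)&=u_0(x) &&\text{on}\quad\R^N.\label{IC}
\end{align}
The function $\varphi$ is continuous and nondecreasing, $u_0$ is bounded, and
\begin{equation}\label{defL}
\begin{split}
\Lv[\psi](x)={}&b\cdot D\psi(x)+\operatorname{tr}\big(\sigma\sigma^TD^2\psi(x)\big)\\
&+\int_{|z|>0}\big(\psi(x+z)-\psi(x)-z\cdot D\psi(x)\mathbf 1_{|z|\le1}\big)\dd\mu(z)
\end{split}
\end{equation}
is the generator of a L\'evy process. We have $\Lv[e^{i\xi\cdot x}]=-\Psi(\xi)e^{i\xi\cdot x}$, where
\[
\Psi(\xi)=-ib\cdot\xi+|\sigma^T\xi|^2+\int_{|z|>0}\big(1-e^{i\xi\cdot z}+i\xi\cdot z\mathbf 1_{|z|\le1}\big)\dd\mu(z)
\]
is called the symbol. Porous medium, fast diffusion and Stefan problems \cite{Vaz07} are of the form \eqref{E}, and so are their fractional versions. Since $\mu$ need not be symmetric and $b$ need not vanish, the class also contains equations with one-sided fractional derivatives, and scalar conservation laws such as $\partial_tu=\partial_x\varphi(u)$.

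Del Teso, Endal and Jakobsen \cite[Theorem 2.3]{DEJ17a} proved that two bounded distributional solutions $u,\hat u$ with the same data coincide under two restrictions: $\Lv$ is symmetric, and $u-\hat u\in L^1(Q_T)$. We remove the second restriction, and replace the first by the \emph{sector condition}
\begin{equation}\label{S}\tag{S}
\text{there is $K\ge0$ such that}\quad|\im\Psi(\xi)|\le K\big(1+\re\Psi(\xi)\big)\quad\text{for all }\xi\in\R^N.
\end{equation}
This condition is familiar from the theory of nonsymmetric Dirichlet forms \cite{BeFo73}. We also show that it is necessary. When $\varphi$ is not affine, the outcome is a dichotomy:
\begin{enumerate}[(i)]
\item if \eqref{S} holds, every $u_0\in L^\infty$ has exactly one bounded solution;
\item if \eqref{S} fails, every $u_0\in L^\infty$ has uncountably many bounded solutions.
\end{enumerate}

The main obstacle in (i) is the lack of symmetry. The resolvent method of \cite{BrCr79,DEJ17a} differentiates a quadratic energy in time. The classical duality method, like the duality lemma of Pierre and Schmitt \cite{PiSc00} (see also \cite{Mou17}), uses that $\int\partial_t\psi\,\Lv[\psi]\dd x$ is a time derivative. Both arguments need $\Lv=\Lv^*$, and under \eqref{S} the antisymmetric part of $\Lv$ can be of the same order as the symmetric part, with an arbitrarily large constant. We instead reduce uniqueness to a maximum principle of Bony type \cite{Bon67} for $\partial_t-a(x,t)\Lv$, where $a$ is only measurable. No Aleksandrov--Bakelman--Pucci estimate is available in this generality, and integral estimates of that kind can fail for nonlocal operators with rough kernels \cite{JiXu26}. Our substitute is an $L^p$-bound, with $p$ close to $1$, for nonnegative solutions of the adjoint equation. It depends only on $K$ and on the bounds for $a$, and it is proved by extending the solution harmonically in the \emph{time} variable.

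For (ii), we observe that when \eqref{S} fails, the linear equation $\partial_tu=\Lv[v]$ has approximate plane waves in every nonvertical direction of the $(u,v)$-plane. This makes the Baire category form of convex integration \cite{DaMa97,DLSz09} applicable. Some care is needed because $\Lv$ is nonlocal and has no smoothing effect, while $u_0$ is only measurable.

Let us describe the earlier uniqueness results. For $\Lv=\Delta$, Brezis and Crandall \cite{BrCr79} treated continuous nondecreasing $\varphi$ under the condition $u-\hat u\in L^1(Q_T)$; for results without this condition see \cite{BCP84,Vaz07}. The theorem of Brezis and Crandall was extended to symmetric pure-jump operators in \cite{DEJ17a}, and to all symmetric L\'evy operators in \cite{DEJ17b}. Barbu and R\"ockner \cite{BaRo22} allow a nonlinear drift next to a fractional Laplacian of order at least one, with $\varphi\in C^1$ and again with $u-\hat u$ integrable. The result closest to (i) is due to Grillo, Muratori and Punzo \cite{GMP20}. They removed the integrability condition when $\Lv=-(-\Delta)^{s/2}$ and $\varphi$ is locally Lipschitz, using the Caffarelli--Silvestre extension. For merely continuous $\varphi$, uniqueness in $L^\infty$ is known in the smaller class of entropy solutions \cite{AnMa10,AnBr20}, and for the filtration equation on weighted graphs \cite{BHSW26}. To our knowledge, (i) is new even for the fractional fast diffusion equation, and no nonsymmetric theory of this generality was known.

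In the negative direction, nonuniqueness of weak solutions is classical for conservation laws. Alibaud and Andreianov \cite{AlAn10} showed that it persists for the Burgers equation with linear fractional diffusion of order less than one. Their equation is not of the form \eqref{E}, but the same threshold appears in Example \ref{examples} (d) below.

\subsection*{Outline}
Section \ref{sec:main} contains the assumptions and the main results. Uniqueness is proved in Section \ref{sec:uniq}, using an estimate for an auxiliary linear equation whose proof is postponed to Section \ref{sec:aux}. Existence and a priori estimates are obtained in Section \ref{sec:ex}, and nonuniqueness in Section \ref{sec:non}. Two elementary lemmas are proved in the appendix.

\subsection*{Notation}
We write $r^+=\max\{r,0\}$, and $\mathbf 1_E$ for the indicator function of $E$. The $x$-gradient is $D$, and $C_b^\infty$ is the space of smooth functions that are bounded together with all their derivatives. Operators defined on $\R^N$ act on functions of $(x,t)$ through the variable $x$. The adjoint $\Lv^*$ is obtained from \eqref{defL} by changing $b$ to $-b$ and reflecting $\mu$; its symbol is $\overline\Psi$. Since $\Lv^*[\psi]\in L^1$ for $\psi\in C_c^\infty$, every $w\in L^\infty$ defines a distribution $\Lv[w]:\psi\mapsto\int w\Lv^*[\psi]$. Standard mollifiers are denoted by $\rho_\delta$.

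\section{The main results}\label{sec:main}

Our standing assumptions are:
\begin{align}
&\varphi\in C(\R)\text{ is nondecreasing};\tag{$\mathrm A_\varphi$}\label{Aphi}\\
&u_0\in L^\infty(\R^N);\tag{$\mathrm A_{u_0}$}\label{Au}\\
&b\in\R^N,\ \sigma\in\R^{N\times N},\text{ and $\mu\ge0$ is a Borel measure on }\R^N\setminus\{0\}\tag{$\mathrm A_{\Lv}$}\label{AL}\\
&\text{with }\textstyle\int\min\{|z|^2,1\}\dd\mu(z)<\infty.\nonumber
\end{align}

\begin{definition}\label{def:sol}
A function $u\in L^\infty(Q_T)$ is a bounded distributional solution of \eqref{E} and \eqref{IC} if, for all $\psi\in C_c^\infty(\R^N\times[0,T))$,
\[
\iint_{Q_T}\big(u\,\partial_t\psi+\varphi(u)\Lv^*[\psi]\big)\dd x\dd t+\int_{\R^N}u_0(x)\psi(x,0)\dd x=0.
\]
\end{definition}

For symmetric $\Lv$ this is the notion used in \cite{DEJ17a}. We state uniqueness in a form that also covers equations with a source term.

\begin{theorem}[Uniqueness]\label{thm:uniq}
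Assume \eqref{Aphi}, \eqref{AL} and \eqref{S}. Let $u,\hat u\in L^\infty(Q_T)$ satisfy
\begin{gather}
\partial_tu-\Lv[\varphi(u)]=\partial_t\hat u-\Lv[\varphi(\hat u)]\qquad\text{in}\quad\mathcal D'(Q_T),\label{c1}\\
\operatorname*{ess\,lim}_{t\to0^+}\int_{\R^N}\big(u(x,t)-\hat u(x,t)\big)\psi(x)\dd x=0\qquad\text{for all}\quad\psi\in C_c^\infty(\R^N).\label{c2}
\end{gather}
Then $u=\hat u$ a.e.\ in $Q_T$.
\end{theorem}

The proof occupies Sections \ref{sec:uniq} and \ref{sec:aux}. The next result, proved in Section \ref{sec:non}, is the converse.

\begin{theorem}[Nonuniqueness]\label{thm:non}
Assume \eqref{Aphi}, \eqref{Au} and \eqref{AL}. If \eqref{S} fails and $\varphi$ is not affine on $\R$, then \eqref{E} and \eqref{IC} have uncountably many bounded distributional solutions. They can be chosen with a common bound that depends only on $\varphi$ and $\|u_0\|_{L^\infty}$.
\end{theorem}

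Under \eqref{S} the solution has the expected properties. To state them we use the weight $\omega:=(I-\Lv^*)^{-1}[e^{-|\cdot|}]$, which is positive, continuous, bounded and integrable.

\begin{theorem}[Existence and a priori estimates]\label{thm:ex}
Assume \eqref{Aphi}, \eqref{Au} and \eqref{AL}. Then \eqref{E} and \eqref{IC} have a bounded distributional solution in $C([0,T];L^1_\loc(\R^N))$. If \eqref{S} also holds, then the solutions $u,\hat u$ with data $u_0,\hat u_0\in L^\infty(\R^N)$ satisfy the following for all $t\in[0,T]$.
\begin{enumerate}[(a)]
\item \textup{($L^1$-contraction)} $\int(u-\hat u)^+(x,t)\dd x\le\int(u_0-\hat u_0)^+\dd x$.
\item \textup{(Comparison)} If $u_0\le\hat u_0$, then $u\le\hat u$. In particular, $\|u(\cdot,t)\|_{L^\infty}\le\|u_0\|_{L^\infty}$.
\item \textup{(Continuous dependence)} Let $|u_0|,|\hat u_0|\le M$ and $\eps>0$, and choose $\Lambda_\eps>0$ such that $|\varphi(r)-\varphi(\hat r)|\le\eps+\Lambda_\eps|r-\hat r|$ for $|r|,|\hat r|\le M$. Then
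\[
\int(u-\hat u)^+(x,t)\,\omega\dd x\le e^{2\Lambda_\eps t}\int(u_0-\hat u_0)^+\omega\dd x+2\eps t\|\omega\|_{L^1}.
\]
\end{enumerate}
\end{theorem}

Together these results settle the uniqueness question for bounded solutions.

\begin{corollary}[Dichotomy]\label{cor:dich}
Assume \eqref{Aphi} and \eqref{AL}. The following are equivalent:
\begin{enumerate}[(a)]
\item for every $u_0\in L^\infty(\R^N)$ there is exactly one bounded distributional solution;
\item for some $u_0\in L^\infty(\R^N)$ there are at most countably many;
\item \eqref{S} holds or $\varphi$ is affine.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (a) implies (b), and (b) implies (c) by Theorem \ref{thm:non}. If (c) holds, existence is given by Theorem \ref{thm:ex}, and uniqueness by Theorem \ref{thm:uniq} or Remark \ref{rem:affine}.
\end{proof}

\begin{example}\label{examples}
\begin{enumerate}[(a)]
\item Symmetric operators satisfy \eqref{S} with $K=0$. Thus uniqueness holds for all the equations of \cite{DEJ17a,DEJ17b} with any bounded data, periodic data included. One instance is $\partial_tu+(-\Delta)^{s/2}(|u|^{m-1}u)=0$ for all $m>0$ and $s\in(0,2]$.
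\item If $\sigma$ is invertible, then \eqref{S} holds for all $b$ and $\mu$, because $|\Psi(\xi)|\le C(1+|\xi|^2)$. It also holds if $\Psi$ is bounded, as for monotone difference operators.
\item The one-sided operator $\Lv[\psi](x)=\int_0^\infty(\psi(x+z)-\psi(x))z^{-1-s}\dd z$ with $s\in(0,1)$ has $\Psi(\xi)=c_s(-i\xi)^s$. It satisfies \eqref{S} with $K=\tan(\pi s/2)$.
\item For $b\ne0$, the operator $-(-\Delta)^{s/2}+b\cdot D$ satisfies \eqref{S} if and only if $s\ge1$. The operator $\partial_{x_1}^2+\partial_{x_2}$ does not satisfy it.
\end{enumerate}
\end{example}

\begin{remark}
The solutions in Theorem \ref{thm:non} take their initial value in the distributional sense of Definition \ref{def:sol}. We do not claim that they have a strong initial trace, or that they differ by integrable functions.
\end{remark}

\section{The proof of uniqueness}\label{sec:uniq}

\subsection{Preliminary results}
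We use the following standard facts \cite{App09,Sat99}. There is a weakly continuous convolution semigroup $(\pi_s)_{s\ge0}$ of probability measures with $\int e^{i\xi\cdot z}\dd\pi_s(z)=e^{-s\Psi(\xi)}$. The operators $S_sw(x):=\int w(x+z)\dd\pi_s(z)$ satisfy
\begin{equation}\label{semigroup}
\tfrac{\mathrm d}{\mathrm ds}S_sw=S_s\Lv[w]=\Lv[S_sw]\qquad\text{for}\quad w\in C_b^\infty(\R^N).
\end{equation}
For $n\in\N$ we define the resolvent and the Yosida approximation by
\[
J_n:=n\int_0^\infty e^{-ns}S_s\dd s,\qquad\Lv_n:=n(J_n-I).
\]
The operator $J_n$ is an average of translations with respect to a probability measure. Hence it preserves positivity and is a contraction on every $L^q$, and the same is true of $e^{s\Lv_n}=e^{-ns}e^{nsJ_n}$. Moreover, $\Lv_n$ has the form
\begin{equation}\label{Lnu}
\Lv^\nu[w](x):=\int_{\R^N}\big(w(x+z)-w(x)\big)\dd\nu(z),\qquad\nu\ge0\text{ a finite measure}.
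\end{equation}
Fix $\chi\in C_c^\infty(\R^N)$ with $0\le\chi\le1$ and $\chi=1$ on the unit ball, and let $\chi_R=\chi(\cdot/R)$.

\begin{lemma}\label{lem:yosida}
Assume \eqref{AL}, and let $w$ belong to $L^\infty(\R^N)$ or $L^\infty(Q_T)$.
\begin{enumerate}[(a)]
\item $J_nw\to w$ in $L^1$ on bounded sets, and in $L^1$ if $w$ is integrable.
\item $\Lv[J_nw]=\Lv_n[w]$. If $\Lv[w]\in L^\infty$, then also $\Lv_n[w]=J_n\Lv[w]$.
\item If \eqref{S} holds, then the symbols of $\Lv_n$ and $\Lv_n^*$ satisfy \eqref{S} with the same $K$.
\item $\sup_n\|\Lv_n[\chi_R]\|_{L^\infty}\to0$ as $R\to\infty$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app}. It is convenient to integrate the equation in time.

\begin{lemma}\label{lem:int}
Assume \eqref{Au} and \eqref{AL}. Let $u,v\in L^\infty(Q_T)$ and $V(x,t):=\int_0^tv(x,s)\dd s$. Then
\begin{equation}\label{lin}
\iint_{Q_T}\big(u\,\partial_t\psi+v\Lv^*[\psi]\big)\dd x\dd t+\int_{\R^N}u_0\psi(\cdot,0)\dd x=0\quad\forall\psi\in C_c^\infty(\R^N\times[0,T))
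\end{equation}
if and only if $u=u_0+\Lv[V]$ in $\mathcal D'(Q_T)$.
\end{lemma}

\begin{proof}
After integration by parts in $t$, \eqref{lin} reads $\iint((u-u_0)\phi-V\Lv^*[\phi])=0$ with $\phi=\partial_t\psi$. Every $\phi\in C_c^\infty(\R^N\times[0,T))$ is of this form. By a cut-off in $t$, it is equivalent to require the identity for $\phi\in C_c^\infty(Q_T)$.
\end{proof}

The central estimate of the paper concerns the bounded operators \eqref{Lnu}. What matters is that its constants do not depend on the mass of $\nu$.

\begin{proposition}[Higher integrability]\label{prop:key}
For every $K\ge0$ and $\Lambda\ge1$ there are $p\in(1,\frac43]$ and $C>0$, depending only on $K$ and $\Lambda$, with the following property. Let the symbol of $\Lv^\nu$ satisfy \eqref{S} with constant $K$. Let $A,B,g\in L^1(\R^{N+1})\cap L^\infty(\R^{N+1})$ be nonnegative, let $\bar g(x):=\int_\R g(x,t)\dd t$ be bounded and a.e.\ positive, and assume
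\begin{equation}\label{AB}
\partial_tA+A=\Lv^\nu[B]+g\quad\text{in }\mathcal D'(\R^{N+1}),\qquad\Lambda^{-1}B\le A\le\Lambda B.
\end{equation}
Then $\|B\|_{L^p(\R^{N+1})}\le C\big(\|g\|_{L^p(\R^{N+1})}+\|\bar g\|_{L^p(\R^N)}\big)$.
\end{proposition}

We prove it in Section \ref{sec:aux}. By duality it gives a maximum principle for functions that need not be continuous in $x$.

\begin{theorem}[Maximum principle]\label{thm:mp}
Assume \eqref{AL} and \eqref{S}, and let $a$ be measurable on $Q_T$ with $\Lambda^{-1}\le a\le\Lambda$. Let $w,\partial_tw,\Lv[w]\in L^\infty(Q_T)$ and $w(\cdot,0)=0$. If $\partial_tw\le a\Lv[w]$ a.e., then $w\le0$ a.e.
\end{theorem}

\begin{proof}
\emph{Step 1: An approximate inequality.} Let $r_n:=\Lambda|\Lv[w]-J_n\Lv[w]|$. By Lemma \ref{lem:yosida} (a) and (b), $r_n$ is uniformly bounded, tends to $0$ in $L^q$ on bounded sets for all $q<\infty$, and $\partial_tw\le a\Lv_n[w]+r_n$. Since $\mathbf 1_{w>0}\Lv_n[w]\le\Lv_n[w^+]$,
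\begin{equation}\label{kato}
\partial_tw^+\le a\Lv_n[w^+]+r_n\qquad\text{a.e.\ in }Q_T.
\end{equation}

\emph{Step 2: The dual problem.} Set $a=1$ outside $Q_T$ and $g(x,t):=e^{-|x|}\mathbf 1_{(0,T)}(t)$. We solve
\begin{equation}\label{dual}
-\partial_tA_n+A_n=\Lv_n^*[aA_n]+g\quad\text{in }\R^{N+1},\qquad A_n=0\quad\text{for }t\ge T.
\end{equation}
For $t<T$ this is the Volterra equation
\[
A_n(x,t)=\int_t^T\exp\Big(-\int_t^s\big(1+na(x,\tau)\big)\dd\tau\Big)\big(nJ_n^*[aA_n]+g\big)(x,s)\dd s.
\]
Picard iteration gives a nonnegative solution that is bounded in $L^1(\R^N)\cap L^\infty(\R^N)$ on bounded time intervals. For $t<0$ we have $A_n(t)=e^te^{|t|\Lv_n^*}A_n(0)$, so $A_n\in L^1(\R^{N+1})\cap L^\infty(\R^{N+1})$. Reverse time and apply Proposition \ref{prop:key} with $B=aA_n$, as allowed by Lemma \ref{lem:yosida} (c). We obtain $p>1$ such that
\begin{equation}\label{Lp}
\sup_n\|A_n\|_{L^p(\R^{N+1})}<\infty.
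\end{equation}
Integration of \eqref{dual} over $\R^{N+1}$ gives $\iint A_n=\iint g$. Integration against $1-\chi_R$ then gives
\begin{equation}\label{tight}
\iint A_n(1-\chi_R)\le\iint g(1-\chi_R)+\Lambda\|\Lv_n[\chi_R]\|_{L^\infty}\iint g.
\end{equation}
By Lemma \ref{lem:yosida} (d), the right-hand side tends to $0$ as $R\to\infty$, uniformly in $n$.

\emph{Step 3: Conclusion.} Multiply \eqref{kato} by $e^{-t}A_n$ and integrate over $Q_T$. There are no boundary terms, since $w(\cdot,0)=0$ and $A_n(\cdot,T)=0$. By \eqref{dual},
\[
\iint_{Q_T}e^{-t}g\,w^+\le\iint_{Q_T}A_nr_n\le\|A_n\|_{L^p}\|r_n\chi_R\|_{L^{p'}(Q_T)}+\|r_n\|_{L^\infty}\iint A_n(1-\chi_R).
\]
Let $n\to\infty$ and then $R\to\infty$. By \eqref{Lp} and \eqref{tight}, $w^+=0$ a.e.
\end{proof}

\subsection{The proof of Theorem \ref{thm:uniq}}
Set
\[
U:=u-\hat u,\qquad\Phi:=\varphi(u)-\varphi(\hat u),\qquad W(x,t):=\int_0^t\Phi(x,s)\dd s.
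\]
By \eqref{c1}, \eqref{c2} and a cut-off near $t=0$, the pair $(U,\Phi)$ satisfies \eqref{lin} with zero initial datum. Lemma \ref{lem:int} gives
\begin{equation}\label{UW}
\Lv[W]=U,\qquad\partial_tW=\Phi,\qquad W(\cdot,0)=0.
\end{equation}

Fix $\eps>0$. Since $\varphi$ is uniformly continuous on bounded sets, there is $\Lambda\ge1$ such that
\[
|\Phi|\le\eps+\Lambda|U|\qquad\text{and}\qquad|U|\le\eps\Lambda\qquad\text{a.e.}
\]
Where $U\ne0$ we have $\Phi/U\ge0$, and we put $a:=\min\{\Lambda,\max\{\Lambda^{-1},\Phi/U\}\}$. Where $U=0$ we have $\Phi=0$, and we put $a:=1$. If $\Phi/U>\Lambda$, then $|\Phi-aU|=|\Phi|-\Lambda|U|\le\eps$. If $\Phi/U<\Lambda^{-1}$, then $|\Phi-aU|\le|U|/\Lambda\le\eps$. In all other cases $\Phi=aU$. Thus
\[
|\partial_tW-a\Lv[W]|\le\eps\qquad\text{a.e.\ in }Q_T.
\]
Theorem \ref{thm:mp}, applied to $w=\pm W-\eps t$, yields $|W|\le\eps t$. This bound does not involve $\Lambda$, and $\eps$ is arbitrary. Hence $W=0$, and $U=\Lv[W]=0$. \qed

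\begin{remark}\label{rem:affine}
If $\varphi(r)=kr+l$ with $k\ge0$, then \eqref{S} is not needed. By \eqref{UW}, the spatial mollification $W^\delta=W*\rho_\delta$ is a classical solution of $\partial_tW^\delta=k\Lv[W^\delta]$ with zero initial value. By \eqref{semigroup}, $s\mapsto S_{k(t-s)}W^\delta(\cdot,s)$ is constant on $[0,t]$, so $W^\delta=0$ and $U=0$.
\end{remark}

\section{Existence and a priori results}\label{sec:ex}

We follow the approximation and compactness scheme of \cite[Section 4]{DEJ17a}, with a weighted estimate in place of the $L^1$-contraction. Splitting a modulus of continuity into a small constant and a linear part is a familiar device; see \cite{AnMa10,AnBr20,BHSW26} for related arguments.

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Let $|u_0|,|\hat u_0|\le M$. The solutions we construct take values in $[-M,M]$, so we may redefine $\varphi$ to be constant on $(-\infty,-M]$ and on $[M,\infty)$. The functions $\varphi_n:=\varphi*\rho_{1/n}$ are Lipschitz and nondecreasing, converge uniformly to $\varphi$, and satisfy
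\begin{equation}\label{modulus}
(\varphi_n(r)-\varphi_n(\hat r))^+\le\eps+\Lambda_\eps(r-\hat r)^+\qquad\text{for all }r,\hat r\in\R.
\end{equation}
For $n\ge2$, let $u_n,\hat u_n\in C^1([0,T];L^\infty(\R^N))$ solve the ordinary differential equation $\partial_tu_n=\Lv_n[\varphi_n(u_n)]$ with data $u_0,\hat u_0$.

\emph{Step 1: Contraction.} Let $U=u_n-\hat u_n$, $U_0=u_0-\hat u_0$, $\Phi=\varphi_n(u_n)-\varphi_n(\hat u_n)$, and $V=\int_0^t\Phi^+\dd s$. Since $\mathbf 1_{U>0}\Phi=\Phi^+$, we have $\partial_tU^+\le\Lv_n[\Phi^+]$, and so
\begin{equation}\label{U+}
U^+\le U_0^++\Lv_n[V].
\end{equation}
By \eqref{modulus}, $\partial_tV\le\eps+\Lambda_\eps U_0^++\Lambda_\eps\Lv_n[V]$. Duhamel's formula gives
\begin{equation}\label{Vest}
0\le V(t)\le\eps t+\Lambda_\eps\int_0^te^{\Lambda_\eps s\Lv_n}U_0^+\dd s.
\end{equation}
For fixed $n$ we may also take $\eps=0$ and replace $\Lambda_\eps$ by the Lipschitz constant of $\varphi_n$. If $U_0^+\in L^1$, it follows that $V(t)\in L^1$ and $\int\Lv_n[V]=0$. By \eqref{U+}, (a) and (b) hold for $u_n,\hat u_n$. Comparison with constants gives $|u_n|\le\|u_0\|_{L^\infty}$.

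\emph{Step 2: The weighted estimate.} We have $\omega=J_1^*[e^{-|\cdot|}]$, so $\Lv^*[\omega]=\omega-e^{-|\cdot|}\le\omega$ by Lemma \ref{lem:yosida} (b). Therefore
\[
\Lv_n^*[\omega]=J_n^*\Lv^*[\omega]\le J_n^*\omega=\omega+\tfrac1n\Lv_n^*[\omega].
\]
Hence $\Lv_n^*[\omega]\le2\omega$ and $e^{s\Lv_n^*}\omega\le e^{2s}\omega$. By \eqref{U+} and \eqref{Vest},
\[
\int U^+\omega\le\int U_0^+\omega+2\int V\omega\le e^{2\Lambda_\eps t}\int U_0^+\omega+2\eps t\|\omega\|_{L^1},
\]
which is (c) for $u_n,\hat u_n$.

\emph{Step 3: Compactness.} Apply Step 2 to $u_0$ and $u_0(\cdot+h)$, in both orders. Choosing first $\eps$ and then $h$ small, we see that $u_n(\cdot+h,t)-u_n(\cdot,t)\to0$ in $L^1_\loc$ as $h\to0$, uniformly in $n$ and $t$. Also $|\partial_t(u_n*\rho_\delta)|\le\|\varphi\|_{L^\infty}\|\Lv[\rho_\delta]\|_{L^1}$. Thus the maps $t\mapsto u_n(\cdot,t)\in L^1_\loc$ are equicontinuous and take values in a compact set. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];L^1_\loc(\R^N))$ to some $u$. For test functions $\psi$ we have $\Lv_n^*[\psi]=J_n^*\Lv^*[\psi]\to\Lv^*[\psi]$ in $L^1$, so $u$ is a bounded distributional solution.

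Estimates (a)--(c) pass to the limit along a common subsequence by Fatou's lemma. Under \eqref{S}, the limits are the only solutions by Theorem \ref{thm:uniq}.
\end{proof}

\section{The proof of nonuniqueness}\label{sec:non}

Throughout this section the assumptions of Theorem \ref{thm:non} hold.

\subsection{Preliminary results}
For $R>0$, let $\Kk_R:=\{(r,\varphi(r)):|r|\le R\}$, and let $\Cc_R$ be its convex hull, a compact subset of $\R^2$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:geom}
For every $M\ge0$ there are $R>0$, $k\ge0$ and $l\in\R$ such that:
\begin{enumerate}[(a)]
\item the segment $\{(r,kr+l):|r|\le M\}$ lies in the interior of $\Cc_R$;
\item there is a countable set $\mathcal D\subset\{\be=(e_1,e_2):e_1\ne0\}$ such that for every $P\in\Cc_R\setminus\Kk_R$, some $\be\in\mathcal D$ satisfies $P+\be\in\Cc_R$ and $P-\be\in\Cc_R$.
\end{enumerate}
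\end{lemma}

Take $M=\|u_0\|_{L^\infty}$ and write $\Kk=\Kk_R$, $\Cc=\Cc_R$. The set of \emph{subsolutions} is
\[
\Xx:=\big\{\bu=(u,v)\in L^\infty(Q_T;\R^2):\ \bu\in\Cc\text{ a.e., and \eqref{lin} holds}\big\}.
\]
It is convex, and compact and metrizable in the weak-$*$ topology. If $\bu\in\Xx$ takes its values in $\Kk$, then $u$ solves \eqref{E} and \eqref{IC}, and $u$ determines $\bu$.

By \eqref{semigroup} and mollification, $\bu^\circ:=(S_{kt}u_0,\,kS_{kt}u_0+l)$ satisfies \eqref{lin}. By Lemma \ref{lem:geom} (a), there is $d>0$ such that
\begin{equation}\label{strict}
\bu^\circ(x,t)+P\in\Cc\qquad\text{for a.e.\ $(x,t)$ and all }|P|\le d.
\end{equation}
In particular $\bu^\circ\in\Xx$.

Our waves will have amplitudes of the form $J_nh$ with $h$ measurable. Such functions may be discontinuous, but they obey a product rule that is uniform in $x$.

\begin{lemma}\label{lem:product}
Let $\|h\|_{L^\infty(\R^N)}\le1$, $\xi\in\R^N$, $\tau\in\R$, and $\phi(x)=\sin(\xi\cdot x+\tau)$. Then
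\[
\big\|\Lv[\phi\,J_nh]-(J_nh)\Lv[\phi]\big\|_{L^\infty}\le4\big(n+\re\Psi(\xi)\big).
\]
\end{lemma}

\begin{proof}
By mollification we may assume $h\in C_b^\infty$. For $\psi\in C_b^\infty$,
\[
\Lv[\phi\psi]-\psi\Lv[\phi]=\phi\Lv[\psi]+2\Gamma[\phi,\psi],
\]
where $\Gamma$ is the nonnegative symmetric bilinear form
\[
\Gamma[\phi,\psi](x):=\sigma^TD\phi\cdot\sigma^TD\psi+\frac12\int\big(\phi(x+z)-\phi(x)\big)\big(\psi(x+z)-\psi(x)\big)\dd\mu(z).
\]
Write $\Gamma[\psi]=\Gamma[\psi,\psi]$. The values of $\Gamma$ at $\sin(\xi\cdot x+\tau)$ and $\cos(\xi\cdot x+\tau)$ add up to $\re\Psi(\xi)$, so $\Gamma[\phi]\le\re\Psi(\xi)$.

For $\Gamma[J_nh]$ we use the reverse Poincar\'e argument of Bakry--\'Emery theory \cite{BGL14}. Jensen's inequality and translation invariance give $\Gamma[S_r\psi]\le S_r\Gamma[\psi]$. Hence
\[
\tfrac{\mathrm d}{\mathrm dr}S_r\big[(S_{s-r}h)^2\big]=2S_r\Gamma[S_{s-r}h]\ge2\Gamma[S_sh]\qquad\text{for }0<r<s,
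\]
and integration in $r$ yields $2s\,\Gamma[S_sh]\le1$. By Minkowski's inequality,
\[
\Gamma[J_nh]^{1/2}\le n\int_0^\infty e^{-ns}(2s)^{-1/2}\dd s=\sqrt{\pi n/2}.
\]
Finally $|\Lv[J_nh]|=|\Lv_n[h]|\le2n$. By the Cauchy--Schwarz inequality, the norm in the statement is at most $2n+\sqrt{2\pi n\re\Psi(\xi)}$, and the lemma follows.
\end{proof}

Consider the bounded functional
\[
I(\bu):=\iint_{Q_T}|\bu|^2e^{-|x|}\dd x\dd t,\qquad\bu\in\Xx.
\]

\begin{proposition}[Perturbation]\label{prop:pert}
Let $\bu\in\Xx$ and $\be=(e_1,e_2)$ with $e_1\ne0$. If the set
\[
E:=\{(x,t)\in Q_T:\ \bu(x,t)+\be\in\Cc\text{ and }\bu(x,t)-\be\in\Cc\}
\]
has positive measure, then $I$ is not weak-$*$ continuous on $\Xx$ at $\bu$.
\end{proposition}

\begin{proof}
Choose $\zeta\in C_c^\infty((0,T))$ with $0\le\zeta\le1$ and $\zeta\mathbf 1_E$ not a.e.\ zero. In Steps 1 and 2 we take $n$ large and $t$ in a neighbourhood of $\supp\zeta$. The symbol $O(1/n)$ refers to the $L^\infty$-norm, with constants independent of $n$.

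\emph{Step 1: Regularization.} Let $\Tt_nh(t):=n\int_t^{t+1/n}J_nh(s)\dd s$ and $\kappa_n:=\Tt_n\mathbf 1_E$. Since $\bu\pm\mathbf 1_E\be\in\Cc$ and $\Tt_n$ is an average, at a.e.\ point we have
\begin{equation}\label{room}
\Tt_n\bu+s\kappa_n\be\in\Cc\qquad\text{for all }|s|\le1.
\end{equation}
Let $V=\int_0^tv\dd s$, so that $\Lv[V]=u-u_0$, and put $V_n:=\Tt_nV+\frac1nJ_nu_0$. By Lemma \ref{lem:yosida} (b), $\frac1n\Lv[J_nu_0]=J_nu_0-u_0$ and $J_nV-V=\frac1nJ_n(u-u_0)$. Also $\Tt_nV-J_nV=O(1/n)$, because $V$ is Lipschitz in $t$. Therefore
\begin{equation}\label{Vn}
\big(u_0+\Lv[V_n],\,\partial_tV_n\big)=\Tt_n\bu,\qquad V_n-V=O(1/n).
\end{equation}

\emph{Step 2: The wave.} Since \eqref{S} fails, there are $\xi_n$ such that $\Psi(\xi_n)=\alpha_n+i\beta_n$ satisfies $|\beta_n|\ge n^2(1+\alpha_n)$. As $\Psi$ is continuous, $|\xi_n|\to\infty$. Define
\[
\vartheta_n:=\xi_n\cdot x-\frac{e_2}{e_1}\beta_nt,\qquad w_n:=-\frac{e_1}{\beta_n}\kappa_n\sin\vartheta_n.
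\]
We have $\Lv[\sin\vartheta_n]=-\alpha_n\sin\vartheta_n-\beta_n\cos\vartheta_n$ and $|\partial_t\kappa_n|\le n$. For each $t$, $\kappa_n(\cdot,t)=J_nh$ for some $h$ with $0\le h\le1$. Since $(n+\alpha_n)/|\beta_n|\le1/n$, Lemma \ref{lem:product} gives
\begin{equation}\label{wave}
\big(\Lv[w_n],\,\partial_tw_n\big)=\kappa_n\be\cos\vartheta_n+O(1/n),\qquad w_n=O(1/n).
\end{equation}

\emph{Step 3: Gluing.} Let $\tilde V_n:=V+\zeta(V_n-V+w_n)$ and $\tilde\bu_n:=(u_0+\Lv[\tilde V_n],\partial_t\tilde V_n)$ on $Q_T$. Since $\tilde V_n(\cdot,0)=0$, Lemma \ref{lem:int} shows that $\tilde\bu_n$ satisfies \eqref{lin}. By \eqref{Vn} and \eqref{wave},
\[
\tilde\bu_n=\Big[(1-\zeta)\bu+\zeta\big(\Tt_n\bu+\kappa_n\be\cos\vartheta_n\big)\Big]+O(1/n).
\]
The bracket lies in $\Cc$ by \eqref{room}. To absorb the error, set
\[
\bu_n:=(1-n^{-1/2})\tilde\bu_n+n^{-1/2}\bu^\circ.
\]
This is a convex combination of the bracket and $\bu^\circ+O(n^{-1/2})$. By \eqref{strict}, $\bu_n\in\Xx$ for large $n$.

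By Lemma \ref{lem:yosida} (a), $\bu_n-\bu-\zeta\mathbf 1_E\be\cos\vartheta_n\to0$ in $L^1_\loc$, with a uniform bound. The Riemann--Lebesgue lemma now shows that $\bu_n\to\bu$ weakly-$*$, while
\[
I(\bu_n)\to I(\bu)+\frac{|\be|^2}2\iint_E\zeta^2e^{-|x|}\dd x\dd t>I(\bu).\qedhere
\]
\end{proof}

\subsection{The proof of Theorem \ref{thm:non}}
The functional $I$ is lower semicontinuous on the compact metric space $\Xx$. By Baire's theorem, its points of continuity form a dense $G_\delta$ set $\mathcal G$. Let $\bu\in\mathcal G$. By Proposition \ref{prop:pert}, the set where $\bu\pm\be\in\Cc$ is null for each $\be\in\mathcal D$. By Lemma \ref{lem:geom} (b), $\bu\in\Kk$ a.e. Thus distinct elements of $\mathcal G$ give distinct solutions of \eqref{E} and \eqref{IC}, all bounded by $R$.

By \eqref{strict} and Proposition \ref{prop:pert} with $\be=(d,0)$, we have $\bu^\circ\notin\mathcal G$. So the convex set $\Xx$ has more than one point, and therefore no isolated points. By Baire's theorem again, $\mathcal G$ is uncountable. \qed

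\section{Auxiliary linear equation}\label{sec:aux}

This section proves Proposition \ref{prop:key}. We extend $A$ and $B$ harmonically in time, and write $\int B^p$ as $p-1$ times a square function of $B$, plus a harmless term. The square function of the bounded ratio $A/B$ is controlled by subharmonicity alone. The equation then bounds the square function of $B$ by that of $A/B$, up to lower order terms, and for $p$ close to $1$ the estimate closes.

The use of $\Delta B^p$ comes from Littlewood--Paley theory \cite[Chapter IV]{Ste70}. Lemma \ref{lem:energy} is in the spirit of the Fisher information bounds of \cite{BKR96}. Combining an energy estimate with a second estimate for the time derivative is modelled on Kaplan's argument \cite{Kap66}.

\subsection{Preliminary results}
Until the last step, $p\in(1,\frac43]$ is arbitrary, and $C$ denotes constants that depend only on $K$ and $\Lambda$, not on $p$. We put $\gamma:=\|g\|_{L^p}+\|\bar g\|_{L^p}$ and $\av h:=\iint_{\R^{N+1}}h\dd x\dd t$.

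For real $h\in L^2(\R^{N+1})$, define
\[
\En[h]:=-\av{h\Lv^\nu[h]}=\frac12\int\big\langle(h(\cdot+z,\cdot)-h)^2\big\rangle\dd\nu(z),\qquad\En_1[h]:=\En[h]+\av{h^2}.
\]
The second expression for $\En$ follows from translation invariance of Lebesgue measure and needs no symmetry. By \eqref{S}, the symbol $\Psi_\nu$ of $\Lv^\nu$ satisfies $|\Psi_\nu|\le(K+1)(1+\re\Psi_\nu)$. Plancherel's theorem gives
\begin{equation}\label{sector}
|\av{h_1\Lv^\nu[h_2]}|\le(K+1)\,\En_1[h_1]^{1/2}\En_1[h_2]^{1/2}.
\end{equation}

\begin{lemma}\label{lem:bar}
The function $\bar B:=\int_\R B\dd t$ is positive a.e., and $\|\bar B\|_{L^p}\le\Lambda\gamma$.
\end{lemma}

\begin{proof}
Let $|\nu|$ be the mass of $\nu$, and $\mathcal Nw:=\int w(\cdot+z)\dd\nu(z)$. Integrating \eqref{AB} in time gives $\int A\dd t+|\nu|\bar B=\mathcal N\bar B+\bar g$. Hence
\[
(\Lambda+|\nu|)\bar B\ge\bar g>0\qquad\text{and}\qquad(\Lambda^{-1}+|\nu|)\bar B\le\mathcal N\bar B+\bar g.
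\]
Iterate the second inequality. The remainder tends to $0$ in $L^1$, so $\bar B\le\sum_{j\ge0}(\Lambda^{-1}+|\nu|)^{-j-1}\mathcal N^j\bar g$. The $L^p$-norm of this sum is at most $\Lambda\|\bar g\|_{L^p}$.
\end{proof}

Let $P_y(t)=\frac1\pi\frac y{t^2+y^2}$ and fix $\delta>0$. From now on $A,B,g$ denote the extensions
\[
A(x,t,y):=\int_\R P_{y+\delta}(t-s)A(x,s)\dd s,\qquad y\ge0,
\]
and likewise for $B$ and $g$. \emph{The operators $\nabla$ and $\Delta$ act only in $(t,y)$}, and subscripts $t,y$ denote partial derivatives. Quantities such as $\av h$ and $\En[h]$ are now functions of $y$.

For a.e.\ $x$, the functions $A$ and $B$ are positive and harmonic in $(t,y)$, and \eqref{AB} holds pointwise. Define
\[
c:=\frac AB\in[\Lambda^{-1},\Lambda],\qquad f:=B^{p/2},\qquad\lambda:=\frac2p-1\in[\tfrac12,1).
\]
Since $|\nabla P_y|=P_y/y$ and $B=f^{1+\lambda}$ is harmonic,
\begin{equation}\label{harnack}
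|\nabla A|\le\frac Ay,\qquad|\nabla B|\le\frac By,\qquad|\nabla f|\le\frac p2\,\frac fy\le\frac fy,\qquad\Delta f=-\lambda\frac{|\nabla f|^2}f.
\end{equation}
Because $\delta>0$, each derivative of $A$ or $B$ in $(t,y)$ is bounded for $0\le y\le1$ by a constant times $B(x,t,0)$. So all integrals below are finite, and we may differentiate under the integral sign and integrate by parts in $t$.

We shall compare the quantities
\begin{gather*}
M:=\av{B^p}(0),\qquad G:=\gamma M^{1-1/p},\\
X:=\int_0^1y\av{|\nabla f|^2}\dd y,\qquad Y:=\int_0^1y\av{f^2|\nabla c|^2}\dd y,\qquad Z:=\int_0^1\En_1[f]\dd y.
\end{gather*}
By the inequalities of Young and H\"older, for all $y\ge0$,
\begin{equation}\label{basic}
\av{f^2}(y)\le M,\qquad\av{gB^{p-1}}(y)\le G.
\end{equation}

\subsection{Estimates for the extension}

\begin{lemma}\label{lem:green}
$M\le4(p-1)X+3\Lambda^p\gamma^p$ and $Y\le4\Lambda^2M$.
\end{lemma}

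\begin{proof}
For $H=B^p$ or $H=c^2B^p$ we have $\av{\Delta H}=\av H''$, and so
\begin{equation}\label{green}
\int_0^1y\av{\Delta H}\dd y=\av H(0)-\av H(1)+\av{H_y}(1).
\end{equation}
If $H=B^p$, then $\Delta H=\frac{4(p-1)}p|\nabla f|^2$, and $|H_y|\le pH$ at $y=1$. Hence $M\le4(p-1)X+3\av{B^p}(1)$. As $\|P_{1+\delta}\|_{L^p}\le1$, Young's inequality in $t$ and Lemma \ref{lem:bar} give $\av{B^p}(1)\le\|\bar B\|_{L^p}^p\le\Lambda^p\gamma^p$.

Now let $H=c^2B^p=A^2B^{p-2}$. Both $B$ and $cB$ are harmonic, so $B\Delta c=-2\nabla B\cdot\nabla c$. Therefore
\begin{align*}
\Delta H&=2B^p|\nabla c|^2+4(p-1)cB^{p-1}\nabla B\cdot\nabla c+p(p-1)c^2B^{p-2}|\nabla B|^2\\
&\ge B^p|\nabla c|^2+(p-1)(4-3p)c^2B^{p-2}|\nabla B|^2\ \ge\ f^2|\nabla c|^2.
\end{align*}
At $y=1$ we have $|H_y|\le3H$ by \eqref{harnack}. Since $\av H\le\Lambda^2M$, \eqref{green} gives the second estimate.
\end{proof}

The next lemma needs a nonlocal chain rule. For $r\ge0$,
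\[
0\le r^{1+\lambda}-1-(1+\lambda)(r-1)\le\lambda(r-1)^2.
\]
The first inequality is convexity, and the second is the arithmetic-geometric mean inequality $r^{1+\lambda}\le\lambda r^2+(1-\lambda)r$. Take $r=f(x+z,t,y)/f(x,t,y)$, multiply by $f^2=B^p$, and integrate against $\nu$. This gives
\begin{equation}\label{chain}
B^{p-1}\Lv^\nu[B]=\tfrac2pf\Lv^\nu[f]+\mathcal R,\qquad\mathcal R\ge0,\qquad\av{\mathcal R}\le2\lambda\En[f].
\end{equation}

\begin{lemma}[Energy estimate]\label{lem:energy}
$Z\le2\Lambda M+\sqrt{XY}+\dfrac G{p-1}$.
\end{lemma}

\begin{proof}
By \eqref{chain}, $-\av{B^{p-1}\Lv^\nu[B]}\ge(1-\lambda)\En[f]=\frac{2(p-1)}p\En[f]$. Set $j(y):=\av{c\,(f^2)_t}$. Integration by parts gives $-\av{A_tB^{p-1}}=\frac{p-1}pj$. Multiplying \eqref{AB} by $B^{p-1}$ and using $A\ge0$ and \eqref{basic}, we find
\[
\En[f]\le\frac12j+\frac p{2(p-1)}G\le\frac12j+\frac G{p-1}.
\]
Another integration by parts in $t$ shows that $j'$ is a Jacobian:
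\[
j'=\av{c_y(f^2)_t-c_t(f^2)_y},\qquad\text{so}\qquad|j'|\le2\av{f|\nabla c||\nabla f|}.
\]
Also $|j(1)|\le2\Lambda M$ by \eqref{harnack}. Hence
\[
\int_0^1j\dd y=j(1)-\int_0^1yj'\dd y\le2\Lambda M+2\sqrt{XY}.
\]
Adding $\int_0^1\av{f^2}\dd y\le M$ completes the proof.
\end{proof}

Let $\eta(y):=y(1-y)$. On $[0,1]$ we have $0\le\eta\le y$ and $|\eta'|\le1$.

\begin{lemma}[Caccioppoli estimate]\label{lem:cacc}
$\int_0^1\eta^2\En_1[f_t]\dd y\le25Z$.
\end{lemma}

\begin{proof}
Fix $z$ and let $h:=f(\cdot+z,\cdot,\cdot)-f$. For fixed $y>0$, consider $F(s,\mathbf q)=|\mathbf q|^2/s$ on the convex cone $\{s>0,\ |\mathbf q|\le s/y\}$. There $|\nabla_{\mathbf q}F|\le2/y$ and $|\partial_sF|\le1/y^2$. By \eqref{harnack}, $(f,\nabla f)$ lies in this cone and $\Delta f=-\lambda F(f,\nabla f)$. Thus
\[
|\Delta h|\le\frac2y|\nabla h|+\frac1{y^2}|h|.
\]
Write $\|\cdot\|$ for the norm of $L^2(\R^{N+1}\times(0,1))$. Integration by parts in $(t,y)$ gives
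\[
\|\eta\nabla h\|^2=-\int_0^1\av{\eta^2h\Delta h+2\eta\eta'hh_y}\dd y\le4\|\eta\nabla h\|\|h\|+\|h\|^2.
\]
So $\|\eta h_t\|^2\le25\|h\|^2$. Integrate this against $\frac12\nu$, and add the inequality $\|\eta f_t\|^2\le\|f\|^2$, which follows from \eqref{harnack}.
\end{proof}

The following lemma is the only place where the sector condition enters.

\begin{lemma}[Time derivative]\label{lem:time}
$\int_0^1y\av{f_t^2}\dd y\le C\big(M+Z+\sqrt{XY}+G\big)$.
\end{lemma}

\begin{proof}
Let $\theta:=B_t/B=\frac2pf_t/f$, so that $|\eta\theta|\le1$ by \eqref{harnack}. Multiply \eqref{AB} by $\theta B^{p-1}$. Using $A_t=cB_t+Bc_t$ and \eqref{chain}, we get the pointwise identity
\[
\frac4{p^2}cf_t^2=-\frac2pff_tc_t+\frac4{p^2}f_t\Lv^\nu[f]+\theta\mathcal R+\theta(g-A)B^{p-1}.
\]
Multiply by $\eta$ and integrate over $\R^{N+1}\times(0,1)$. The first term on the right contributes at most $2\sqrt{XY}$. By \eqref{sector} and Lemma \ref{lem:cacc}, the second contributes at most
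\[
4(K+1)\Big(\int_0^1\eta^2\En_1[f_t]\dd y\Big)^{1/2}Z^{1/2}\le20(K+1)Z.
\]
The third contributes at most $2Z$ by \eqref{chain}, and the fourth at most $G+\Lambda M$ by \eqref{basic}. Since $4c/p^2\ge\Lambda^{-1}$, this proves the estimate with the weight $\eta$ in place of $y$. The difference is $y-\eta=y^2$, and $y^2\av{f_t^2}\le\av{f^2}\le M$.
\end{proof}

\begin{lemma}[Rellich estimate]\label{lem:rellich}
$X\le M+4\int_0^1y\av{f_t^2}\dd y$.
\end{lemma}

\begin{proof}
Let $e(y):=\av{f_y^2-f_t^2}$. Integration by parts in $t$ gives $e'=2\av{f_y\Delta f}$. By \eqref{harnack}, $e(1)\le M$ and
\[
y|f_y\Delta f|\le\frac{p\lambda}2|\nabla f|^2\le\frac12|\nabla f|^2.
\]
Therefore
\[
X-2\int_0^1y\av{f_t^2}\dd y=\int_0^1ye\dd y=\frac{e(1)}2-\int_0^1y^2\av{f_y\Delta f}\dd y\le\frac M2+\frac X2.\qedhere
\]
\end{proof}

\subsection{The proof of Proposition \ref{prop:key}}
Combine Lemmas \ref{lem:rellich}, \ref{lem:time} and \ref{lem:energy} with the bound $Y\le4\Lambda^2M$. This gives
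\[
X\le C\Big(M+\sqrt{XM}+\frac G{p-1}\Big).
\]
As $X$ is finite, $X\le C_0\big(M+\frac G{p-1}\big)$ for some $C_0=C_0(K,\Lambda)$ that is independent of $p$. By Lemma \ref{lem:green},
\[
M\le4(p-1)C_0M+4C_0\gamma M^{1-1/p}+3\Lambda^p\gamma^p.
\]
Now fix $p:=1+\min\{\frac13,\frac1{8C_0}\}$. The first term on the right can be absorbed, and Young's inequality gives $M\le C\gamma^p$. Here $M^{1/p}$ is the $L^p$-norm of the time convolution of $P_\delta$ with the original function $B$, and $C$ does not depend on $\delta$. Letting $\delta\to0^+$ finishes the proof. \qed

\appendix
\section{Technical results}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:yosida}]
(a) The probability measures $n\int_0^\infty e^{-ns}\pi_s\dd s$ converge weakly to $\delta_0$. Integrate against them the $L^1$-norm of $w(\cdot+z)-w$, taken on a bounded set or on the whole space. This norm is a bounded continuous function of $z$ that vanishes at $z=0$.

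(b) For $w\in C_b^\infty$, use \eqref{semigroup} and integrate by parts in $s$. The general case follows by mollification, which commutes with $\Lv$ and $J_n$.

(c) The symbol of $\Lv_n$ is $\Psi_n=n\Psi/(n+\Psi)$. Let $\varrho:=n^2/|n+\Psi|^2\le1$. Then $\im\Psi_n=\varrho\im\Psi$ and $\re\Psi_n=\varrho(\re\Psi+|\Psi|^2/n)\ge\varrho\re\Psi$. Hence $|\im\Psi_n|\le K(1+\re\Psi_n)$. The symbol of $\Lv_n^*$ is $\overline{\Psi_n}$.

(d) By (b) and Taylor's formula, for $R\ge1$,
\[
\|\Lv_n[\chi_R]\|_{L^\infty}\le\|\Lv[\chi_R]\|_{L^\infty}\le\frac CR+C\int_{|z|>1}\min\Big\{1,\frac{|z|}R\Big\}\dd\mu(z).
\]
The right-hand side tends to $0$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:geom}]
(a) Let $\Cc_\infty$ be the convex hull of the whole graph of $\varphi$. Its closure is the intersection of the closed half-planes that contain the graph. These correspond to the affine minorants and majorants of $\varphi$ on $\R$.

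If there is no affine majorant, the closure contains the epigraph of $\varphi$, and we take $k=0$ and $l>\varphi(M)$. If there is no affine minorant, we take $k=0$ and $l<\varphi(-M)$. If both exist, they all have the same slope $k$, and $k\ge0$ because $\varphi$ is nondecreasing. The closure is then the strip $\{(r,v):l_-\le v-kr\le l_+\}$, where $l_-$ and $l_+$ are the infimum and supremum of $\varphi(r)-kr$. Since $\varphi$ is not affine, $l_-<l_+$, and we take $l$ strictly between them.

In each case the segment lies in the interior of $\overline{\Cc_\infty}$, which equals the interior of $\Cc_\infty$. By compactness, it lies in the interior of a convex polygon with vertices in $\Cc_\infty$. These vertices belong to $\Cc_R$ for $R$ large.

(b) The extreme points of $\Cc_R$ lie in $\Kk_R$. Any other point of $\Cc_R$ is an interior point, or lies in the relative interior of a maximal segment $[P_i,P_i']\subset\partial\Cc_R$. There are at most countably many such segments. Their endpoints are extreme, so they lie on the graph of $\varphi$, and no such segment is vertical. We let $\mathcal D$ consist of the vectors $(1/j,0)$ and $(P_i'-P_i)/j$ with $j\in\N$.
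\end{proof}

\end{document}
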